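\documentclass[leqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Mcal}{\mathcal{M}}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\begin{document}
\title{Fisher Zeros and Dynamical Phase Transitions of Quantum Spin Chains via Transfer Operators}
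\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider translation invariant quantum spin chains with exponentially decaying few-body interactions. We prove that the Loschmidt rate function is piecewise analytic wherever it is finite and that, along suitable ring sizes, the Fisher zeros accumulate on analytic curves. Neither integrability nor a bound on the time is assumed. The possible critical exponents are exactly the positive rational numbers other than the even integers, and the dynamical phase transitions of the transverse field Ising chain persist under small perturbations. The proofs rest on a trace formula for a transfer operator on a Fock space.
\end{abstract}

\section*{Introduction}

Let $H_L$ be the Hamiltonian of a translation invariant quantum spin chain on a ring of $L$ sites, and let $\varphi_L$ be a state. We study the entire functions
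\begin{equation}\label{intro-Z}
Z_L(z):=\varphi_L\big(e^{zH_L}\big)
\end{equation}
and the growth rates
\begin{equation}\label{intro-r}
r(z):=\limsup_{L\to\infty}|Z_L(z)|^{1/L},\qquad f(t):=-\log r(-it)\quad(t\in\R).
\end{equation}
If $\varphi_L$ is the trace, then $Z_L$ is the partition function at complex temperature. If $\varphi_L$ is a pure state, then $Z_L(-it)$ is the \textit{Loschmidt amplitude} for returning to that state at time $t$, and $f$ is the \textit{rate function}. In both cases the zeros of $Z_L$ are called \textit{Fisher zeros}. Heyl, Polkovnikov and Kehrein \cite{HPK13} found that for the transverse field Ising chain the zeros accumulate on curves, and that $f$ has a corner whenever such a curve crosses the time axis. Singularities of $f$ have been known since then as \textit{dynamical quantum phase transitions}; see \cite{He18} for a survey.

This picture is expected to hold for general chains. The rate function should exist as a limit and be analytic between isolated critical times. The zeros should lie on curves, although in two dimensions they can fill areas \cite{SK84}. The corners should survive perturbations which destroy integrability. There is much numerical and perturbative evidence, see e.g.\ \cite{KS13}, \cite{AS14}, \cite{He15}, \cite{PPV18}. In particular, Andraschko and Sirker \cite{AS14} explain the corners as crossings of eigenvalues of a Trotterized transfer matrix. Singularities other than corners occur as well \cite{Wu20}, so one also wants to know which critical exponents are possible.

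To our knowledge, apart from exactly solvable cases, proofs have been available only in regimes without transitions. Cluster expansions show analyticity for small $|z|$, see \cite{WA23}. For the XXZ chain the Trotter limit of the transfer matrix is controlled at high temperature in \cite{GGKS20}. The absence of transitions at real temperature goes back to Araki \cite{Ar69}; for interactions of infinite range see \cite{PP23}, \cite{KK25}. The difficulty for large non-real $z$ is that $Z_L(z)$ results from cancellations of exponential size, so that even an exponentially small error may exceed it.

We answer these questions for all interactions which couple a bounded number of spins and decay exponentially, at an arbitrary rate. The state may be the trace, a product state, a matrix product state, or a Gibbs state. We show that $r$ is continuous and vanishes only on a closed polar set, which is discrete if the range is finite. Off this set $r$ is locally the largest modulus of the roots of a polynomial with holomorphic coefficients (Theorem~\ref{main-thm}). It follows that the Fisher zeros accumulate on a locally finite union of analytic arcs (Theorem~\ref{zeros-thm}) and that the critical times are isolated (Theorem~\ref{rate-thm}). The $\limsup$ defining $f$ is a limit along a set of ring sizes with bounded gaps, for all times outside a set of Hausdorff dimension zero. Both of these restrictions are necessary (Example~\ref{limit-ex}). The critical exponents which occur are exactly the positive rational numbers other than the even integers (Theorem~\ref{rate-thm} and Proposition~\ref{exponent-prop}). Corners caused by a simple crossing, such as those of the Ising chain, are stable (Theorem~\ref{stability-thm} and Example~\ref{ising-ex}).

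The method comes from the work of Hilgert and Rilke \cite{HR08} on classical chains, which builds on \cite{Ma80}. They write the coupling at distance $k$ as $\langle \mathbb{B}^{k-1}v|w\rangle$ and store the interactions crossing a bond in a Fock space, on which one step along the chain acts through $\mathbb{B}$. If $\mathbb{B}$ lies in a Schatten class, they obtain a trace formula, and from it the meromorphic continuation of the dynamical zeta function
\begin{equation}\label{zeta-def}
\zeta(w):=\exp\Big(\sum_{L=1}^\infty\frac{w^L}{L}\,Z_L\Big).
\end{equation}
In a quantum chain every stored interaction also carries a time. Transfer operators on such time histories are used, for short range interactions at real temperature, in \cite{OA26} and \cite{Gr26}. In our situation the analog of $\mathbb{B}$ is not compact, and in general no power of the transfer operator is compact. The main new point is Theorem~\ref{ess-thm}: for \textit{all complex} couplings the essential spectral radius is at most $\theta$ times the spectral radius, where $\theta<1$ is the decay rate. The familiar bound for H\"older potentials \cite{Po86} involves instead the spectral radius of the operator with absolute values taken, which is of no help in the presence of strong cancellations. Our bound depends on the number of bodies being bounded. Without this hypothesis the critical times can be dense in an interval (Example~\ref{dense-ex}). We do not treat open chains or power law interactions.

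Section~\ref{sums-sec} collects facts about sums of exponentials. In Section~\ref{zeros-sec} we derive the structure of zeros and rate functions from a local trace formula. The transfer operators are constructed in Section~\ref{fock-sec}, and their essential spectral radius is estimated in Section~\ref{ess-sec}. Section~\ref{trace-sec} contains the trace formula and the main theorems. Section~\ref{examples-sec} is devoted to examples.

\section{Sums of Exponentials}\label{sums-sec}

A subset of $\N$ has \textit{bounded gaps} if it meets every interval in $\N$ of some fixed length. If $\Theta$ is a finite subset of the unit circle and $\epsilon>0$, then
\begin{equation}\label{bohr}
\{L\in\N\mid |\vartheta^L-1|<\epsilon\text{ for all }\vartheta\in\Theta\}
\end{equation}
has bounded gaps, because a rotation of a torus is minimal on each orbit closure. This gives the first part of the next lemma. The second part is Tur\'an's second main theorem, see \cite[Ch.~5]{Mo94}.

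\begin{Lemma}\label{turan-lemma}
Let $\lambda_1,\ldots,\lambda_m\in\C$ with $r:=\max_j|\lambda_j|>0$, and put $s_L:=r^{-L}\sum_j\lambda_j^L$.
\begin{enumerate}
\item $\limsup_L|s_L|$ is the number of indices $j$ with $|\lambda_j|=r$. The same holds if $L$ runs through the even numbers only.
\item $\max_{1\le k\le m}|s_{L+k}|\ge2\big(\frac{m}{8e(L+m)}\big)^m$ for all $L\in\N$.\qed
\end{enumerate}
\end{Lemma}

By an \textit{analytic arc} we mean the image of a compact interval under a non-constant real analytic map.

\begin{Lemma}\label{max-lemma}
Let $\ell_1,\ldots,\ell_p$ be holomorphic on a disc around $0$, with $\ell_j-\ell_k$ non-constant for $j\neq k$, and let $u:=\max_j\re\ell_j$.
\begin{enumerate}
\item $u$ is harmonic near a point $v$ if and only if exactly one index attains the maximum at $v$.
\item Near $0$, the set where $u$ is not harmonic is empty or a finite union of analytic arcs starting at $0$. On an arc separating regions where $u=\re\ell_j$ and $u=\re\ell_k$, the measure $\Delta u$ equals $|d\im(\ell_j-\ell_k)|$.
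\end{enumerate}
\end{Lemma}

\begin{proof}
If $u$ is harmonic near $v$ and $j$ attains the maximum at $v$, the minimum principle gives $u=\re\ell_j$ near $v$. This can hold for only one $j$. The converse is clear.

Let $h=\ell_j-\ell_k$ with $j\ne k$ and $\re h(0)=0$. Then $h-h(0)$ is a power of a local coordinate, so near $0$ the set $\{\re h=0\}$ consists of finitely many regular analytic arcs starting at $0$. On a short piece of such an arc, with $0$ removed, each function $\re(\ell_{j'}-\ell_{k'})$ vanishes identically or nowhere. Hence the set of maximizing indices is constant along it. By (i) the set in (ii) is therefore a union of such arcs and possibly $\{0\}$. It is not $\{0\}$ alone, since $u$ is continuous. Finally, the normal derivative of $u$ jumps by $|h'|$ across a separating arc, and $|h'|\,|dv|=|d\im h|$ along it.
\end{proof}

\begin{Lemma}\label{sublevel-lemma}
Let $\phi_1,\ldots,\phi_p$ be smooth real functions on a compact interval $I$ whose derivatives are pairwise distinct at every point, and let $m\ge1$. There is a constant $C$ such that for all large $L$, all small $\eta>0$ and all $a_j\in\C$ with $1\le|a_j|\le m$, the set where $g:=\sum_ja_je^{iL\phi_j}$ satisfies $|g|\le\eta$ is covered by $CL$ intervals of length $C\eta^{1/p}$.
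\end{Lemma}

\begin{proof}
For $0\le k\le p$ we have $L^{-k}g^{(k)}=\sum_j(i\phi_j')^ka_je^{iL\phi_j}+O(1/L)$. The Vandermonde matrix of the $i\phi_j'$ has a bounded inverse on $I$. So there is $\delta>0$ with $\max_{k<p}L^{-k}|g^{(k)}|\ge4\delta$ on $I$ for large $L$. The functions $L^{-k}g^{(k)}$, $k<p$, have Lipschitz constants $O(L)$. We can thus divide $I$ into $O(L)$ intervals, on each of which $|h^{(k)}|\ge\delta$ for some $k<p$ and some $h\in\{\re g,\im g\}$.

Fix such an interval and let $\eta<\delta$. If $k=0$, it contains no point with $|g|\le\eta$. If $k\ge1$, Rolle's theorem shows that $\{|h|\le\eta\}$ has at most $2k+1$ components in it. On a component of length $l$, the $k$-th difference of $h$ with step $l/k$ gives $\delta(l/k)^k\le2^k\eta$. Hence $l\le2p(\eta/\delta)^{1/p}$.
\end{proof}

\section{Zeros and Rate Functions}\label{zeros-sec}

Let $(Z_L)_{L\in\N}$ be any sequence of entire functions, and define $r$ and $f$ by (\ref{intro-r}). We say that a \textit{local trace formula} holds on an open set $X\subset\C$ if every $z_0\in X$ has a neighborhood $U$ on which
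\begin{equation}\label{ltf}
\Big|Z_L(z)-\sum_{j=1}^m\lambda_j(z)^L\Big|\le C\tau^L\qquad(L\in\N),
\end{equation}
where the $\lambda_j(z)$ are the roots of a monic polynomial with coefficients holomorphic on $U$, and $0<\tau<\max_j|\lambda_j(z_0)|$. We assume this throughout the section.

By Lemma~\ref{turan-lemma}~(i) we have $r=\max_j|\lambda_j|$ near $z_0$. By Puiseux's theorem there is $q\in\N$ such that all roots become holomorphic functions of $v$ when $z=z_0+v^q$. We move the roots which are not of maximal modulus at $v=0$ into the error term. We group the others into classes with constant quotients and choose a representative $e^{\ell_j}$ in each class. If $U$ is a small disc, we obtain for some $\epsilon>0$
\begin{equation}\label{normal-form}
Z_L(z)=\sum_{j=1}^pa_j(L)\,e^{L\ell_j(v)}+O\big(e^{-\epsilon L}r(z)^L\big),\qquad
\log r(z)=\max_j\re\ell_j(v),
\end{equation}
whenever $z=z_0+v^q\in U$. The differences $\ell_j-\ell_k$ are non-constant for $j\neq k$. Moreover $a_j(L)=\sum\vartheta^L$, where $\vartheta$ runs through the quotients by $e^{\ell_j}$ of the roots in the $j$-th class. These \textit{phases} $\vartheta$ have modulus one, and one of them equals $1$.

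In particular $\log r$ is continuous and subharmonic on $X$. Let $\Sigma$ be the set of points of $X$ near which it is not harmonic. The following theorem is a variant of the theorem of Beraha, Kahane and Weiss \cite{BKW78}; compare also \cite{So04} and \cite{BBCKK04}.

\begin{Theorem}\label{zeros-thm}
Near each of its points $\Sigma$ is a finite union of analytic arcs starting at that point. Let $V$ be open and relatively compact in $X$.
\begin{enumerate}
\item There is $m\in\N$ such that $\max_{1\le k\le m}|Z_{L+k}|^{1/L}\to r$ uniformly on $V$.
\item There is a set $\Lcal\subset\N$ with bounded gaps along which $|Z_L|^{1/L}\to r$ locally uniformly on $V\setminus\Sigma$.
\item Along $\Lcal$ the measures $\frac1L\sum_{Z_L(z)=0}\delta_z$ converge vaguely on $V$ to $\frac1{2\pi}\Delta\log r$, and the zeros accumulate in $V$ exactly on $\Sigma\cap V$. On an arc separating dominant roots $\lambda$ and $\lambda'$ the limit measure is $\frac1{2\pi}|d\arg(\lambda/\lambda')|$.
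\end{enumerate}
\end{Theorem}

\begin{proof}
The descriptions of $\Sigma$ and of $\Delta\log r$ follow from (\ref{normal-form}) and Lemma~\ref{max-lemma}. Cover $\overline V$ by finitely many discs on which (\ref{ltf}) and (\ref{normal-form}) hold and $\inf r>\tau$. Then (i) follows from Lemma~\ref{turan-lemma}~(ii), with $m$ the largest degree which occurs.

Let $\Lcal$ be the set (\ref{bohr}) formed with $\epsilon=1$ and the phases of all these discs. For $L\in\Lcal$ we have $1\le|a_j(L)|\le m$. Near a point outside $\Sigma$ a single term of (\ref{normal-form}) dominates, by Lemma~\ref{max-lemma}~(i). This gives (ii), and it shows that no zeros accumulate in $V\setminus\Sigma$.

The subharmonic functions $\frac1L\log|Z_L|$, $L\in\Lcal$, are uniformly bounded above on $V$ and converge to $\log r$ almost everywhere. By the compactness theorem for subharmonic functions \cite[Thm.~4.1.9]{Ho83} they converge in $L^1_{\rm loc}(V)$. Applying the Laplacian gives the convergence of measures. The support of the limit is $\Sigma\cap V$, which proves (iii).
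\end{proof}

If all phases equal $1$, one can take $\Lcal=\N$. A real number $t_0$ with $-it_0\in X$ is a \textit{critical time} if $f$ is not real analytic at $t_0$. Its \textit{critical exponent} is the supremum of all $a$ such that $f(t_0+x)=P(x)+O(|x|^a)$ as $x\to0$ for some polynomial $P$. Thus a corner has exponent $1$.

\begin{Theorem}\label{rate-thm}
\begin{enumerate}
\item If $-it_0\in X$, then on each side of $t_0$ the function $f$ is given by a convergent power series in $|t-t_0|^{1/q}$ for some $q\in\N$. Hence a compact interval $I$ with $-iI\subset X$ contains only finitely many critical times.
\item Every critical exponent is a positive rational number and is not an even integer.
\item Let $V$ and $\Lcal$ be as in Theorem~\ref{zeros-thm}. Then $-\frac1L\log|Z_L(-it)|\to f(t)$ along $\Lcal$ for all $t$ with $-it\in V$, except for a set of Hausdorff dimension zero.
\end{enumerate}
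\end{Theorem}

\begin{proof}
(i) After a rotation of $v$, formula (\ref{normal-form}) reads
\begin{equation}\label{f-max}
-f(t_0+x)=\max_j\re\ell_j(v)\qquad\text{whenever }v^q=x .
\end{equation}
Among finitely many real analytic functions of $v\in[0,\delta)$ one is largest throughout, if $\delta$ is small. This proves the claim for $x\ge0$. For $x\le0$ use $v^q=-x$.

(ii) By (i), the exponent $\alpha$ is the first order at which one of the two series contains a fractional power, or at which the two coefficients of an integer power of $x$ differ. Such an order exists at a critical time, and it is positive since $f$ is continuous. Suppose that $\alpha=2n$. Then
$$
-f(t_0+x)=P(x)+c_\pm x^{2n}+o(x^{2n})\qquad(x\to0^\pm)
$$
with $\deg P<2n$ and $c_+\neq c_-$. Let $\ell(v)=\sum_kb_kv^k$ attain the maximum in (\ref{f-max}) for small $v>0$. For small real $x$ of either sign, average the inequality $-f(t_0+x)\ge\re\ell(v)$ over the $q$ solutions of $v^q=x$. This yields
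$$
-f(t_0+x)\ge\sum_k\re(b_{kq})\,x^k=P(x)+c_+x^{2n}+o(x^{2n}),
$$
where the equality comes from comparing coefficients for $x>0$. Taking $x<0$ we get $c_-\ge c_+$. By symmetry $c_+\ge c_-$, a contradiction.

(iii) We work in one of the discs used to define $\Lcal$. Away from its center we choose a branch of $v$ and regard the $\ell_j$ as analytic functions of $t$. For $j\ne k$ discard the zeros of $(\ell_j-\ell_k)'$, and those of $\re(\ell_j-\ell_k)$ unless this function vanishes identically. We have removed a countable set, and the rest is a countable union of compact intervals $I$. On such an interval the set $J$ of maximizing indices is constant, and the functions $\phi_j:=\im\ell_j$, $j\in J$, have pairwise distinct derivatives. For some $\epsilon'>0$ we have on $I$
$$
e^{Lf(t)}Z_L(-it)=\sum_{j\in J}a_j(L)\,e^{iL\phi_j(t)}+O(e^{-\epsilon'L}).
$$
The right hand side is bounded. Let $0<\delta<\epsilon'$. By Lemma~\ref{sublevel-lemma}, for large $L\in\Lcal$ its modulus is at least $e^{-\delta L}$ outside $O(L)$ intervals of length $O(e^{-\delta L/p})$. Since $\sum_LLe^{-a\delta L/p}<\infty$ for all $a>0$, the points lying in these intervals for infinitely many $L$ form a set of Hausdorff dimension zero. Now let $\delta\to0$ along a sequence.
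\end{proof}

\section{Transfer Operators on Fock Spaces}\label{fock-sec}

We first describe the spin chains. The one site space is $\C^d$. Fix $\kappa\in\N$, $0<\theta<1$ and a countable set $\Acal$. For each $a\in\Acal$ we are given a \textit{range} $k_a\in\N_0$, matrices $O_{a,0},\ldots,O_{a,k_a}\in\Mat(d)$ of norm at most one, of which \textit{at most $\kappa$ differ from the identity}, and a number $\gamma_a>0$. We assume
\begin{equation}\label{Gamma}
\Gamma:=\sum_{a\in\Acal}(k_a+1)\,\theta^{-k_a}\gamma_a<\infty .
\end{equation}
Let $\Bcal$ be the Banach space of families $c=(c_a)_{a\in\Acal}$ of measurable functions $c_a:[0,1]\to\C$ with $\|c\|:=\sup_{a,s}|c_a(s)|/\gamma_a<\infty$. For $c\in\Bcal$ put
$$
H_L(c,s):=\sum_{x\in\Z/L\Z}\ \sum_{a:\,k_a<L}c_a(s)\,O_{a,0}^{(x)}O_{a,1}^{(x+1)}\cdots O_{a,k_a}^{(x+k_a)},
$$
where $O^{(x)}$ denotes $O$ acting at the site $x$. Further fix a linear map $E:\Mat(d)\to\Mat(D)$, and define a linear functional on $\Mat(d)^{\otimes L}$ by
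$$
\varphi_L(O_1\otimes\cdots\otimes O_L):=\trace\big(E(O_1)\cdots E(O_L)\big).
$$
The \textit{partition function} is its value on the time ordered exponential,
\begin{equation}\label{dyson}
Z_L[c]:=\sum_{n=0}^\infty\ \int_{0<s_1<\cdots<s_n<1}\varphi_L\big(H_L(c,s_n)\cdots H_L(c,s_1)\big)\,ds .
\end{equation}

\begin{Remark}\label{scope-remark}
\begin{enumerate}
\item Every translation invariant interaction $\Phi$ with $\Phi(Y)=0$ for $|Y|>\kappa$ and $\|\Phi(Y)\|\le Ce^{-\epsilon\,{\rm diam}\,Y}$ is of this form, for any $\theta\in(e^{-\epsilon},1)$. Indeed, expand the $\Phi(Y)$ with $\min Y=0$ in matrix units. The number of terms of range $k$ grows polynomially in $k$, so one can take $\gamma_a=e^{-\epsilon k_a}$.
\item If $c$ does not depend on $s$, then $Z_L[zc]$ is the function (\ref{intro-Z}). The trace and the product states correspond to $D=1$. The matrix product state with matrices $V_1,\ldots,V_d$ corresponds, up to normalization, to $E(O)=\sum_{j,k}O_{jk}\overline{V_j}\otimes V_k$.
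\item Using the two halves of $[0,1]$ one can write $\trace(e^{zH_L}e^{-\beta H_L'})$ as $Z_L[b+zc]$. This covers Gibbs states of a second Hamiltonian $H'_L$, again up to normalization. The partition function in a complex magnetic field is of the form $Z_L[b+zc]$ too.\qed
\end{enumerate}
\end{Remark}

A \textit{term} is a pair $e=(a,x)\in\Acal\times\Z$. It starts at $x_e:=x$, ends at $y_e:=x+k_a$, and places the matrix $O_{a,j}$ at the site $x+j$. We write $c_e:=c_a$ and $\gamma_e:=\gamma_a$. For a set $S$ of terms let $\Omega(S)$ be the set of \textit{configurations} $\omega=\{(e_1,s_1),\ldots,(e_n,s_n)\}$ with $n=|\omega|\ge0$, $e_j\in S$ and $0<s_1<\cdots<s_n<1$. It carries the measure $d\omega$ given by counting measure in $n$ and the $e_j$ and Lebesgue measure in the $s_j$. The empty configuration has mass one. Then $L^2(\Omega(S))$ is the symmetric Fock space over $L^2(S\times[0,1])$, in the form due to Guichardet \cite{Gu72}. For disjoint $S$ and $S'$, taking unions identifies $\Omega(S)\times\Omega(S')$ with $\Omega(S\cup S')$ up to null sets. For $g:S\to[0,\infty)$ one has
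\begin{equation}\label{exp-formula}
\int_{\Omega(S)}\prod_{(e,s)\in\omega}g(e)\,d\omega=\exp\Big(\sum_{e\in S}g(e)\Big).
\end{equation}
We abbreviate $c(\omega):=\prod_{(e,s)\in\omega}c_e(s)$.

Let $\Ecal_n:=\{e\mid x_e\le n<y_e\}$ be the set of terms which \textit{cross the cut} $n$. For $e\in\Ecal_n$ put $\mu_n(e):=\gamma_e\,\theta^{x_e+y_e-2n}$. Each $a$ gives $k_a$ terms in $\Ecal_n$, and for these $|x_e+y_e-2n|\le k_a$. Therefore
\begin{equation}\label{weights}
\sum_{e\in\Ecal_n}\mu_n(e)\le\Gamma,\qquad
\sum_{e\in\Ecal_n}\frac{\gamma_e^2}{\mu_n(e)}\le\Gamma,\qquad
\mu_m=\theta^{2(n-m)}\mu_n\ \text{ on }\Ecal_m\cap\Ecal_n .
\end{equation}
We extend $\mu_n$ multiplicatively to configurations and set
$$
\Fcal_n:=L^2\big(\Omega(\Ecal_n),\mu_n(\omega)\,d\omega;\,\C^D\big).
$$
Translation identifies each $\Fcal_n$ unitarily with $\Fcal:=\Fcal_0$.

An \textit{insertion} $\iota$ is a finite set of triples $(x,s,O)$, consisting of a site, a time and a matrix of norm at most one, in which no pair $(x,s)$ occurs twice. Given a configuration $\omega$ and an insertion $\iota$, multiply the matrices which they place at the site $x$ in the order of their times, later ones to the left, and let $W_x(\omega,\iota)$ be the image of this product under $E$. For fixed $\iota$, coinciding times occur only for a null set of $\omega$. We have $\|W_x\|\le\|E\|$.

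For $m<n$ let $S_{m,n}:=\{e\mid m<x_e\le n\}$. We define the \textit{transfer operator} $\Mcal^\iota_{m,n}:\Fcal_n\to\Fcal_m$ as the following integral of weighted composition operators:
\begin{equation}\label{M-def}
(\Mcal_{m,n}^\iota F)(\omega):=\int_{\Omega(S_{m,n})}c(\eta)\Big(\prod_{x=m+1}^nW_x(\omega\cup\eta,\iota)\Big)F\big((\omega\cup\eta)|_{\Ecal_n}\big)\,d\eta .
\end{equation}
Here $x$ increases from left to right, and $\omega|_S$ is the part of $\omega$ with terms in $S$.

To estimate it we integrate out the set $I_{m,n}:=\{e\mid m<x_e\le y_e\le n\}$ of interior terms. This gives the \textit{segment amplitude}
$$
A_{m,n}(\iota):=\int_{\Omega(I_{m,n})}c(\eta)\prod_{x=m+1}^nW_x(\eta,\iota)\,d\eta\ \in\Mat(D).
$$
A configuration $\omega$ of other terms acts on the segment as an insertion of at most $\kappa|\omega|$ matrices, since identity matrices can be omitted. We denote this insertion by $\omega$ as well. Let $\xi$, $\omega_-$ and $\omega_+$ be configurations with terms in $\Ecal_m\cap\Ecal_n$, $\Ecal_m\setminus\Ecal_n$ and $\Ecal_n\setminus\Ecal_m$, respectively. Since $S_{m,n}$ is the disjoint union of $I_{m,n}$ and $\Ecal_n\setminus\Ecal_m$, formula (\ref{M-def}) becomes
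\begin{equation}\label{M-split}
(\Mcal_{m,n}^\iota F)(\xi\cup\omega_-)=\int c(\omega_+)\,A_{m,n}(\iota\cup\xi\cup\omega_-\cup\omega_+)\,F(\xi\cup\omega_+)\,d\omega_+ .
\end{equation}
The configuration $\xi$ of terms passing over the whole segment is left unchanged. If we decompose $\Fcal_n$ and $\Fcal_m$ according to $p=|\xi|$, then $\Mcal^\iota_{m,n}$ becomes an orthogonal direct sum of \textit{blocks} indexed by $p\in\N_0$. We write $\|\cdot\|_2$ for the Hilbert-Schmidt norm.

\begin{Lemma}\label{block-lemma}
Suppose that $\|A_{m,n}(\iota\cup\omega)\|\le B_0B_1^{|\omega|}$ for almost all $\omega\in\Omega(\Ecal_m\cup\Ecal_n)$, and put $B_2:=\sqrt D\,B_0\exp\big(\frac12B_1^2\,\Gamma\,(1+\|c\|^2)\big)$. Then the $p$-th block of $\Mcal^\iota_{m,n}$ has norm at most $B_2(B_1\theta^{n-m})^p$. The block with $p=0$ has Hilbert-Schmidt norm at most $B_2$.
\end{Lemma}

\begin{proof}
For fixed $\xi$, formula (\ref{M-split}) defines an integral operator $K^\xi$ from $L^2(\mu_n(\omega_+)\,d\omega_+;\C^D)$ to $L^2(\mu_m(\omega_-)\,d\omega_-;\C^D)$. By (\ref{exp-formula}) and (\ref{weights}),
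$$
\|K^\xi\|_2^2=\iint|c(\omega_+)|^2\,\|A_{m,n}(\iota\cup\xi\cup\omega_-\cup\omega_+)\|_2^2\,\frac{\mu_m(\omega_-)}{\mu_n(\omega_+)}\,d\omega_-d\omega_+\le B_2^2B_1^{2|\xi|}.
$$
The block with $p=0$ is $K^\emptyset$. If $F$ is supported on $|\xi|=p$, then the last identity in (\ref{weights}) gives
$$
\|\Mcal^\iota_{m,n}F\|^2=\theta^{2(n-m)p}\int\|K^\xi F(\xi\cup\cdot)\|^2\mu_n(\xi)\,d\xi\le B_2^2(B_1\theta^{n-m})^{2p}\|F\|^2 .
$$
\end{proof}

\begin{Prop}\label{M-prop}
\begin{enumerate}
\item The operators $\Mcal^\iota_{m,n}$ are bounded. One has $\|\Mcal^\iota_{n-1,n}\|\le C_0$ with a constant which is independent of $\iota$ and uniform for $c$ in bounded sets.
\item $\Mcal^\iota_{l,m}\Mcal^\iota_{m,n}=\Mcal^\iota_{l,n}$ for $l<m<n$. In particular $\Mcal^\emptyset_{m,n}=\Mcal^{n-m}$, where $\Mcal=\Mcal(c):=\Mcal^\emptyset_{0,1}$ is regarded as an operator on $\Fcal$.
\item The map $c\mapsto\Mcal(c)$ is holomorphic on $\Bcal$ in the operator norm.
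\end{enumerate}
\end{Prop}

\begin{proof}
By (\ref{exp-formula}), Lemma~\ref{block-lemma} applies with $B_1=1$ and $B_0=(\|E\|e^{\Gamma\|c\|})^{n-m}$. This proves (i). The same estimate holds if in (\ref{M-def}) we replace $c_e$, $W_x$ and $F$ by $\|c\|\gamma_e$, $\|E\|$ and $|F|$. Hence all integrals converge absolutely almost everywhere.

Now (ii) follows from Fubini's theorem and $S_{l,n}=S_{l,m}\cup S_{m,n}$. In fact, terms in $S_{m,n}$ place no matrices at sites $x\le m$, and a term starting at a site $\le m$ can place one at a site $x>m$ only if it lies in $\Ecal_m$.

Finally, the part of (\ref{M-def}) with $|\eta|=k$ is a homogeneous polynomial of degree $k$ in $c$. Comparison with the couplings $R\gamma_e$ bounds its norm by $C_R(\|c\|/R)^k$ for every $R>0$. This proves (iii).
\end{proof}

\section{The Essential Spectral Radius}\label{ess-sec}

Let $r[c]$ be the spectral radius of $\Mcal(c)$. In this section we fix $c_0\in\Bcal$ and $\rho>r[c_0]$. Some power satisfies $\|\Mcal(c_0)^k\|<\rho^k$. By continuity there are a bounded neighborhood $U$ of $c_0$ and a constant $C_1\ge1$ with
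\begin{equation}\label{power-bound}
\|\Mcal(c)^n\|\le C_1\rho^n\qquad(c\in U,\ n\in\N_0).
\end{equation}
All constants below are uniform in $c\in U$. The bound on the amplitudes used in Proposition~\ref{M-prop} ignores all cancellations. The next lemma shows that they survive an insertion, at a fixed cost per inserted matrix.

\begin{Lemma}\label{insertion-lemma}
There is $B\ge1$ such that $\|A_{m,n}(\iota)\|\le B^{1+|\iota|}\rho^{n-m}$ for all $m<n$ and all insertions $\iota$.
\end{Lemma}

\begin{proof}
For $y\in\C^D$ let $F\in\Fcal_n$ take the value $y$ at the empty configuration and vanish elsewhere. By (\ref{M-split}) we have $(\Mcal^\iota_{m,n}F)(\emptyset)=A_{m,n}(\iota)y$. The empty configuration has mass one, so $\|A_{m,n}(\iota)\|\le\|\Mcal^\iota_{m,n}\|$.

Write $\Mcal^\iota_{m,n}$ as the product of the operators $\Mcal^\iota_{x-1,x}$. Such a factor equals $\Mcal$ unless $\iota$ places a matrix at $x$. If this happens for $k\le|\iota|$ of the sites, the remaining factors form at most $k+1$ powers of $\Mcal$. Proposition~\ref{M-prop}~(i) and (\ref{power-bound}) give $\|\Mcal^\iota_{m,n}\|\le C_1^{k+1}C_0^k\rho^{n-m-k}$. So we may take $B=C_1\max(1,C_0/\rho)$.
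\end{proof}

Let $\Kcal_n$ be the block with $p=0$ of $\Mcal^n=\Mcal^\emptyset_{0,n}$, extended by zero to an operator on $\Fcal$.

\begin{Theorem}\label{ess-thm}
There is a constant $C$ such that for all $c\in U$ and $n\in\N$
\begin{equation}\label{K-bounds}
\|\Kcal_n\|_2\le C\rho^n,\qquad\|\Mcal^n-\Kcal_n\|\le C(\theta\rho)^n .
\end{equation}
For every $c\in\Bcal$ the spectrum of $\Mcal(c)$ in $\{|\lambda|>\theta\,r[c]\}$ consists of isolated eigenvalues of finite algebraic multiplicity.
\end{Theorem}

\begin{proof}
By Lemma~\ref{insertion-lemma} we can apply Lemma~\ref{block-lemma} with $B_0=B\rho^n$ and $B_1=B^\kappa$. It is here that we use the bound $\kappa$ on the number of bodies. We get $B_2\le C\rho^n$, which is the first estimate. As soon as $B^\kappa\theta^n\le1$ we also get
$$
\|\Mcal^n-\Kcal_n\|\le\sup_{p\ge1}B_2(B^\kappa\theta^n)^p\le CB^\kappa(\theta\rho)^n .
$$
The finitely many other $n$ are covered by enlarging $C$.

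As $\Kcal_n$ is compact, the image of $\Mcal(c_0)$ in the Calkin algebra has spectral radius at most $\theta\rho$. Outside this radius the spectrum of a bounded operator consists of isolated eigenvalues of finite algebraic multiplicity \cite{Nu70}. Since $c_0$ and $\rho>r[c_0]$ were arbitrary, the last assertion follows.
\end{proof}

\section{Trace Formulae for Quantum Spin Chains}\label{trace-sec}

The powers of $\Mcal$ need not have a trace. We therefore cut the ring into three segments and use the operators $\Kcal_n$. For $L\ge3$ write $L=n_1+n_2+n_3$ with $\lfloor L/3\rfloor\le n_j\le\lceil L/3\rceil$.

\begin{Lemma}\label{ring-lemma}
Let $\rho$ and $U$ be as in Section~\ref{ess-sec}. Then, uniformly for $c\in U$,
$$
|Z_L[c]|\le C\rho^L,\qquad\big|Z_L[c]-\trace(\Kcal_{n_1}\Kcal_{n_2}\Kcal_{n_3})\big|\le C\theta^{L/3}\rho^L .
$$
If $R\in\N$ and $k_a\le R$ for all $a$, then $\Mcal^L$ is trace class and $Z_L[c]=\trace\Mcal^L$ for $L\ge3R$.
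\end{Lemma}

\begin{proof}
The terms of the ring are the pairs $(a,x)$ with $k_a<L$ and $x\in\Z/L\Z$. By (\ref{dyson}), $Z_L[c]$ is the integral of $c(\omega)\trace\prod_{x=1}^LW_x(\omega,\emptyset)$ over all configurations of such terms. Put $m_0=0$ and $m_j=n_1+\cdots+n_j$. Let $S$ be the set of terms of the ring which cross at least one of the cuts $m_1,m_2,m_3$ modulo $L$. Every other term is interior to one of the three segments. Integrating these out, we find
\begin{equation}\label{ring-formula}
Z_L[c]=\int_{\Omega(S)}c(\omega)\,\trace\big(A_{m_0,m_1}(\omega)A_{m_1,m_2}(\omega)A_{m_2,m_3}(\omega)\big)\,d\omega .
\end{equation}
A configuration $\omega$ inserts at most $\kappa|\omega|$ matrices in the three segments together. By Lemma~\ref{insertion-lemma} the integrand is bounded by
$$
DB^3\rho^L\prod_{(e,s)\in\omega}\big(B^\kappa\|c\|\gamma_e\big).
$$
By (\ref{Gamma}) the sum of the $\gamma_e$ over $S$ is at most $3\Gamma$, and the terms of range greater than $L/3$ contribute at most $3\Gamma\theta^{L/3}$ to it. Thus (\ref{exp-formula}) gives the first estimate. It also shows that the integral of the bound over all configurations containing a term of range greater than $L/3$ is at most $C\theta^{L/3}\rho^L$.

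A term which crosses two of the cuts has range greater than $L/3$. Up to the stated error we may therefore restrict (\ref{ring-formula}) to $\omega=\omega_1\cup\omega_2\cup\omega_3$, where the terms of $\omega_j$ cross the cut $m_j$ only. By (\ref{M-split}) the kernel of $\Kcal_n$ with respect to $d\omega_+$ is $c(\omega_+)A_{0,n}(\omega_-\cup\omega_+)$ if no term of $\omega_\pm$ crosses both ends of the segment, and zero otherwise. So the restricted integral is the cyclic integral of the kernels of $\Kcal_{n_1},\Kcal_{n_2},\Kcal_{n_3}$. As these operators are Hilbert-Schmidt, it equals the trace of their product.

If all $k_a\le R$ and $L\ge3R$, then no term crosses two cuts. In that case there is no error, and $\Kcal_{n_j}=\Mcal^{n_j}$.
\end{proof}

The proof shows that the two estimates remain valid if some or all terms of range greater than $L/3$ are omitted from $H_L$. So the results below do not depend on how the longest interactions are wrapped around the ring.

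\begin{Theorem}\label{trace-thm}
Let $c_0\in\Bcal$ with $r[c_0]>0$, and let $\theta^{1/3}r[c_0]<\tau<r[c_0]$. There are a neighborhood $U$ of $c_0$, a constant $C$ and a number $\sigma\in(0,\tau)$ with the following property. For $c\in U$ the spectrum of $\Mcal(c)$ in $\{|\lambda|>\sigma\}$, counted with algebraic multiplicity, consists of the roots $\lambda_1(c),\ldots,\lambda_m(c)$ of a monic polynomial with holomorphic coefficients, and
$$
\Big|Z_L[c]-\sum_{j=1}^m\lambda_j(c)^L\Big|\le C\tau^L\qquad(L\in\N).
$$
\end{Theorem}

\begin{proof}
Choose $\rho>r[c_0]$ with $\theta\rho^3<\tau^3$. By Theorem~\ref{ess-thm} there is $\sigma$ with $\theta\rho<\sigma<\tau^3/\rho^2$ such that the circle $|\lambda|=\sigma$ misses the spectrum of $\Mcal(c_0)$. Note that $\sigma<\tau$. For $c$ near $c_0$ the resolvent is uniformly bounded on this circle. Hence the Riesz projection $P=P(c)$ for the spectrum outside the circle is holomorphic in $c$ and has constant finite rank $m\ge1$, and $\|\Mcal^n(1-P)\|\le C\sigma^n$. The power sums $\trace(\Mcal^nP)=\sum_j\lambda_j(c)^n$ are holomorphic. By Newton's identities so are the coefficients of $\prod_j(\lambda-\lambda_j(c))$.

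From (\ref{power-bound}) and (\ref{K-bounds}) we obtain
$$
\|\Kcal_n-\Mcal^nP\|\le C\sigma^n,\qquad\|\Kcal_n\|_2+\|\Mcal^nP\|_2\le C\rho^n .
$$
In $\trace(\Kcal_{n_1}\Kcal_{n_2}\Kcal_{n_3})$ we replace the factors $\Kcal_{n_j}$ by $\Mcal^{n_j}P$, one at a time. At each step we estimate the difference in the operator norm and the other two factors in the Hilbert-Schmidt norm. This gives
$$
\big|\trace(\Kcal_{n_1}\Kcal_{n_2}\Kcal_{n_3})-\trace(\Mcal^LP)\big|\le C(\sigma\rho^2)^{L/3}\le C\tau^L .
$$
Since $\theta^{1/3}\rho<\tau$, Lemma~\ref{ring-lemma} proves the claim for $L\ge3$. The cases $L=1,2$ only affect the constant.
\end{proof}

\begin{Corollary}\label{zeta-cor}
The function $c\mapsto r[c]$ is continuous on $\Bcal$, and $r[c]=\limsup_L|Z_L[c]|^{1/L}$. The zeta function (\ref{zeta-def}) of the sequence $Z_L[c]$ extends to a meromorphic function without zeros on $\{w\mid\theta^{1/3}r[c]\,|w|<1\}$. Its poles there are the inverse eigenvalues of $\Mcal(c)$, with their algebraic multiplicities.
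\end{Corollary}

\begin{proof}
If $r[c]>0$, use Theorem~\ref{trace-thm}, the continuity of roots and Lemma~\ref{turan-lemma}~(i). Note that $\zeta(w)\prod_j(1-\lambda_jw)$ is the exponential of a series which converges for $|w|<1/\tau$. If $r[c]=0$, use (\ref{power-bound}) and the first estimate of Lemma~\ref{ring-lemma} with arbitrarily small $\rho$.
\end{proof}

We can now prove our main result.

\begin{Theorem}\label{main-thm}
Let $b,c\in\Bcal$ and $Z_L(z):=Z_L[b+zc]$. Suppose that the function $r$ in (\ref{intro-r}) does not vanish identically. Then $r$ is finite and continuous on $\C$, and $N:=\{z\mid r(z)=0\}$ is a closed polar set. If the ranges $k_a$ are bounded, then $N$ is discrete. A local trace formula holds on $X=\C\setminus N$. Consequently all conclusions of Theorems~\ref{zeros-thm} and \ref{rate-thm} hold there.
\end{Theorem}

\begin{proof}
By Corollary~\ref{zeta-cor} the function $r(z)=r[b+zc]$ is continuous, and Theorem~\ref{trace-thm} gives the local trace formula. Thus $\log r$ is subharmonic on $X$. It is also upper semicontinuous on $\C$ and equal to $-\infty$ on $N$, hence subharmonic on $\C$. So $N$ is polar.

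If all $k_a\le R$, then Lemma~\ref{ring-lemma} and Lidskii's theorem show that $Z_L$ vanishes on $N$ for all $L\ge3R$. One of these entire functions is not identically zero, so $N$ is discrete.
\end{proof}

In all cases listed in Remark~\ref{scope-remark} one has $r(0)>0$, so the hypothesis is satisfied. Polar sets have Hausdorff dimension zero. The times $t$ with $-it\in N$ are those at which $f$ is infinite, and the theorem does not exclude that critical times accumulate at such a time.

We call $t_0$ a \textit{simple crossing} if $f$ is finite but not differentiable at $t_0$, and $\Mcal(b-it_0c)$ has exactly two eigenvalues of maximal modulus, both algebraically simple.

\begin{Theorem}\label{stability-thm}
Let $t_0$ be a simple crossing for $(b,c)$. There is an open interval $I\ni t_0$ such that for all $(b',c')$ close to $(b,c)$ the rate function has exactly one critical time in $I$. It is a simple crossing, has exponent $1$, and depends real analytically on $(b',c')$. At all other points of $I$ the $\limsup$ in (\ref{intro-r}) is a limit.
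\end{Theorem}

\begin{proof}
Apply Theorem~\ref{trace-thm} at $c_0=b-it_0c$. The two simple roots $\lambda_1,\lambda_2$ are holomorphic near $c_0$, and the other roots stay smaller in modulus. So near $t_0$ the rate function is $-\max(\log|\lambda_1|,\log|\lambda_2|)$, evaluated at $b'-itc'$. Since $f$ is not differentiable at $t_0$, the function $t\mapsto\log|\lambda_1/\lambda_2|$ has a simple zero there when $(b',c')=(b,c)$. The implicit function theorem gives a unique nearby zero for $(b',c')$, which is again simple. At all other times a single root dominates.
\end{proof}

\section{Ising Chains and Further Examples}\label{examples-sec}

In this section the Hamiltonians are selfadjoint and $\varphi_L$ is a pure product state. We begin with the model of \cite{HPK13}.

\begin{Example}[Transverse field Ising chain]\label{ising-ex}
Let $H_L=-\sum_j(\sigma^z_j\sigma^z_{j+1}+g\sigma^x_j)$ with $-1<g<1$, and start from the state in which all $\sigma_j^x=1$. For even $L$ the Jordan-Wigner transformation gives the well-known formula (cf.\ \cite{HPK13}, \cite{He18})
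$$
|Z_L(-it)|=\prod_{k=\frac\pi L,\frac{3\pi}L,\ldots,\pi-\frac\pi L}|h(k,t)|,\qquad h(k,t)=\cos(\epsilon_kt)+in_k\sin(\epsilon_kt),
$$
where $\epsilon_k=2\sqrt{1+g^2-2g\cos k}$ and $n_k=2(g-\cos k)/\epsilon_k$. Put $k_*=\arccos g$. We claim that each $t_0\in\frac{\pi}{\epsilon_{k_*}}(\frac12+\Z)$ is a simple crossing.

The function $h$ is entire, and it is even and $2\pi$-periodic in $k$. The only zeros of $h(\cdot,t_0)$ in $[-\pi,\pi]$ are $\pm k_*$. At $(k_*,t_0)$ the derivative $\partial_th$ is real and non-zero, while $\im\partial_kh=\pm1$. Hence the zero $k_*$ continues to an analytic function $k(t)$ with $\im k'(t_0)\neq0$. Write $h(k,t)=(2\cos k(t)-2\cos k)\,\tilde h(k,t)$. For $t$ near $t_0$ the function $\log|\tilde h|$ is real analytic in $(k,t)$, and even and periodic in $k$. Its sum over the above momenta is therefore $La(t)+o(1)$ with $a$ real analytic. The other factors multiply to a Chebyshev polynomial, and we get
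$$
|Z_L(-it)|=2\,\big|\cos\big(Lk(t)/2\big)\big|\;e^{La(t)+o(1)}\qquad(L\text{ even}).
$$
By Theorem~\ref{trace-thm} and Lemma~\ref{turan-lemma}~(i) it follows that $f(t)=-a(t)-\frac12|\im k(t)|$, which has a corner at $t_0$. It also follows that at $t_0$ there are two eigenvalues of maximal modulus, counted with multiplicity. They are distinct, because $|\cos(Lk_*/2)|$ does not tend to $1$. This proves the claim.

By Theorem~\ref{stability-thm} each of these transitions persists, as a corner, when a sufficiently small multiple of any interaction as in Remark~\ref{scope-remark}~(i) is added to $H_L$. This includes a longitudinal field and a next nearest neighbor coupling, the non-integrable perturbations studied numerically in \cite{KS13}.\qed
\end{Example}

The next lemma produces chains with a prescribed finite transfer matrix.

\begin{Lemma}\label{realization-lemma}
Let $\nu_{jk}$, $1\le j,k\le q$, be finitely supported probability measures on $\R$, and let $T(t)$ be the matrix with entries $\frac1q\int e^{-ity}\,d\nu_{jk}(y)$. There are a nearest neighbor Hamiltonian and a product state with $Z_L(-it)=\trace T(t)^L$ for $L\ge2$.
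\end{Lemma}

\begin{proof}
Equip $\{1,\ldots,q\}\times\R^{q\times q}$ with the product of the uniform distribution and all the $\nu_{jk}$. Its $L^2$-space has finite dimension. We take it as the one site space, with the constant function $1$ as state. Let the interaction of two neighbors $(j,y)$ and $(k,y')$ be multiplication by $y_{jk}$. Integrating over the variables $y$ at all sites gives the formula.
\end{proof}

\begin{Prop}\label{exponent-prop}
Every positive rational number $\alpha$ which is not an even integer is a critical exponent for some nearest neighbor Hamiltonian and some product state.
\end{Prop}

\begin{proof}
Write $\alpha=p/q$ with $p$ and $q$ even. The $p$-jets at $t=1$ of the functions $\int e^{-ity}d\nu(y)$, with $\nu$ as in Lemma~\ref{realization-lemma}, form the convex hull of the points $((-iy)^ke^{-iy})_{0\le k\le p}\in\C^{p+1}$, $y\in\R$. If $0$ were not an interior point of this set, there would be a non-zero polynomial $P$ with $\re(P(y)e^{-iy})\ge0$ for all real $y$. This is impossible, since $\arg P(y)$ converges as $y\to\infty$. Hence every sufficiently small jet occurs.

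Let $J(x)$ be the $q\times q$ matrix with ones on the superdiagonal, $x^p$ in the lower left corner and zeros elsewhere. For small $\delta>0$ we can choose the $\nu_{jk}$ such that $T(1+x)=\delta(1+J(x))+O(|x|^{p+1})$. For bounded $\lambda$ we then have
$$
\det\big(\lambda-\delta^{-1}T(1+x)\big)=(\lambda-1)^q-x^p+O(|x|^{p+1}).
$$
Substitute $\lambda=1+|x|^\alpha y$ and divide by $x^p=|x|^p$. As $x\to0$ the result tends to $y^q-1$ locally uniformly. By Hurwitz's theorem the spectral radius of $T(1+x)$ is $\delta(1+|x|^\alpha+o(|x|^\alpha))$. Thus $f(1+x)=f(1)-|x|^\alpha+o(|x|^\alpha)$, and the exponent is $\alpha$.
\end{proof}

\begin{Example}\label{limit-ex}
Both matrices below are of the kind allowed in Lemma~\ref{realization-lemma}.
\begin{enumerate}
\item \textit{The ring sizes have to be restricted.} The circulant matrix with first row $\frac13(\cos t,e^{-it},e^{it})$ has the eigenvalues $\cos t$ and $\pm\frac1{\sqrt3}\sin t$. Hence
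$$
Z_L(-it)=(\cos t)^L+\big(1+(-1)^L\big)\Big(\frac{\sin t}{\sqrt3}\Big)^L .
$$
For all $t\in(\frac\pi3,\frac{2\pi}3)$ the even and the odd rings have different decay rates.

\item \textit{Exceptional times have to be allowed.} Let $T(t)=\frac12\left(\begin{smallmatrix}e^{-it}&\cos t\\ \cos t&e^{it}\end{smallmatrix}\right)$. On $I=(\frac\pi4,\frac{3\pi}4)$ we have $Z_L(-it)=2(\frac12\sin t)^L\cos(L\phi(t))$ with $\phi(t)=\arccos(\cot t)$. Let $\Lcal\subset\N$ be any infinite set. For every $n$, the set of $t\in I$ such that $|\cos(L\phi(t))|<e^{-L^2}$ for some $L\ge n$ in $\Lcal$ is open and dense. By Baire's theorem the convergence in Theorem~\ref{rate-thm}~(iii) fails on a dense $G_\delta$ subset of $I$.\qed
\end{enumerate}
\end{Example}

Finally we show that exponential decay alone, however fast, does not suffice. Renewal models of a similar kind are the standard source of zeta functions without meromorphic continuation, cf.\ \cite{Po86}.

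\begin{Example}[Dense critical times]\label{dense-ex}
Let $P_0,\ldots,P_4$ be the coordinate projections of $\C^5$, and take the product state of the vector $5^{-1/2}(1,\ldots,1)$. Fix $K>0$. Let $G$ be the convex function on $[0,1]$ with $G(0)=K$ whose derivative is the Cantor function. Then
$$
\psi(y):=\max_{0\le s\le1}\big(sy-G(s)\big)\ge-K
$$
has a corner at every dyadic rational $y\in(0,1)$, because $G'=y$ on an interval. Choose integers $0\le j_n\le n$ such that the sequence $j_n/n$ is dense in $[0,1]$. For $n\in\N$ put
$$
\Pi_n:=P_2\otimes(P_0+P_1)^{\otimes j_n}\otimes P_3^{\otimes(n-j_n)}\otimes P_4,\qquad
a_n:=\frac{e^{-2K}}{10\,n^2}\,e^{-nG(j_n/n)} .
$$
Let $H_L$ be the sum of all translates of $\sum_{j=0}^4jP_j$ and of the $a_n\Pi_n$ with $n+2\le L$. The couplings decay at least like $e^{-Kn}$, but the number of bodies is unbounded.

All terms commute. Two different translated projections $\Pi_n$, $\Pi_{n'}$ with overlapping supports have product zero, because $P_2$ occurs only at the beginning and $P_4$ only at the end. Expanding $e^{-ita_n\Pi_n}=1+(e^{-ita_n}-1)\Pi_n$, we see that $Z_L(-it)$ is a sum over tilings of the ring. A single site has weight $\chi(t)=\frac15\sum_{j=0}^4e^{-ijt}$, and a tile of length $n+2$ has a weight $b_n(t)$ with
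$$
|b_n(t)|=|e^{-ita_n}-1|\;5^{-n-2}\,e^{j_ny(t)},\qquad y(t):=\log|2\cos(t/2)| .
$$
Put $F(w):=\chi w+\sum_nb_nw^{n+2}$. Marking the tile which covers a given site, we get $\sum_LZ_Lw^L=wF'/(1-F)$, that is, $\zeta=1/(1-F)$.

For $0<t\le2$ the series $F$ has radius of convergence $R=5e^{-\psi(y(t))}\le5e^K$, and $\sum_n|b_n|R^{n+2}\le\frac15\sum_nn^{-2}<\frac12$. Since $\chi(2\pi/5)=0$, we have $|\chi(t)|R<\frac12$ on an interval around $t_0=2\pi/5$. For these $t$ the function $1-F$ has no zeros in $|w|<R$, so the series $\log\zeta$ has radius of convergence exactly $R$. Hence
$$
f(t)=\log5-\psi(y(t)).
$$
As $y(t_0)=\log\frac{1+\sqrt5}2\in(0,1)$ and $y'(t_0)\ne0$, the rate function is finite and has a dense set of corners near $t_0$.\qed
\end{Example}

\end{document}
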